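\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\swapnumbers
\newtheorem*{main-theorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\ACVF}{\mathrm{ACVF}}
\newcommand{\RCVF}{\mathrm{RCVF}}
\newcommand{\ind}{\mathrm{ind}}
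\newcommand{\alg}{\mathrm{alg}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title[The elementary theory of Berkovich and Huber spaces]{The elementary theory of Berkovich and Huber spaces over $\C_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first-order theory of the Berkovich and Huber spaces over $\C_p$, with quantifiers over all their points in each bounded degree, is decidable and NIP. So is the theory of the pair formed by $\C_p$ and a large spherically complete extension. Types over $\C_p$ need not be definable, so these structures lie outside the theory of beautiful pairs.

The results follow from an effective elimination theorem for pairs $(L,K)$, where $K$ is any countable real-valued field of finite dp-rank and $L$ is a large algebraically closed extension. Its source is a general fact, proved by Baire category: over a countable structure of finite dp-rank, quantifiers over a definably presented complete ultrametric space can be eliminated. We also treat real closed valued fields, and we show that the conclusions fail for some non-separable complete algebraically closed fields.
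\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hrushovski and Loeser \cite{HL} study the Berkovich space of a variety through a space of definable types. Cubides Kovacsics, Hils and Ye \cite{CHY} brought Huber's adic spaces and the real analytification of \cite{JSY} into this picture. They proved that the corresponding spaces of definable types are strict pro-definable, by eliminating quantifiers in suitable stably embedded pairs of valued fields, called \emph{beautiful pairs}. Over a maximally complete algebraically closed field with value group $\R$, the definable types account for all analytic points. Statements that quantify over those points then reduce to first-order statements about the base field.

Does this remain true over the base fields of arithmetic geometry? Over $\C_p$, the points of type 4 and the points with irrational radius are types that are not definable. One can extend scalars to make a given point definable, but the base field must then be named by a predicate if we wish to speak about it. Thus the question concerns a pair $(L,\C_p)$ in which $\C_p$ is not stably embedded.

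Such pairs are wild in general. The theory of pairs of real closed fields is undecidable \cite{Baur1}, and so is the theory of immediate pairs of henselian valued fields \cite{Delon2}. The positive results known to us require the extension to be separated (vs-defectless) or dense, or to be built from these two cases \cite{Baur2,Delon1,Leloup,HR,CHY}. A point of type 4 generates an extension of neither kind. Continuous logic does accommodate such points \cite{BY}, but it expresses only approximate statements.

We show that the question has a positive answer over every separable complete algebraically closed field. Definability of types is replaced by genericity in the sense of Baire category.

\subsection{Summary of main results and new concepts}

By a \emph{real-valued field} we mean a field with a non-trivial non-archimedean absolute value in $\R_{\geq0}$. To such a field $F$ we attach a many-sorted structure $\cA(F)$ (Definition~\ref{def:adic}). Besides the valued field $F$, it has for all $n$ and $d$ a sort for the points $p$ of Huber's affine $n$-space, each seen through the relation $|f|_p\leq|g|_p$ on polynomials of degree at most $d$. The adic space is the projective limit of these sorts. Affine varieties, semi-algebraic subsets and morphisms are definable level by level. If $|F^\times|$ is dense, so is the quotient map to the Berkovich space.

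We call an algebraically closed valued field $L$ \emph{of Huber type} if it is non-trivially valued and $\aleph_1$-saturated. We call it \emph{of Berkovich type} if it is real-valued and spherically complete, with $|L|=\R_{\geq0}$ and uncountable residue field.

\begin{main-theorem}
Let $F$ be a complete algebraically closed real-valued field with a countable dense subset, such as $\C_p$ or its tilt $\C_p^\flat$. Let $\Omega\supseteq F$ be of Berkovich type.
\begin{enumerate}[(1)]
\item The structures $\cA(F)$ and $(\Omega,F)$ are decidable and NIP.
\item Their theories depend only on the characteristic and the residue characteristic of $F$.
\item A sentence about either structure holds in residue characteristic $0$ if and only if it holds for $\C_p$ for almost all $p$, if and only if it holds for $\C_p^\flat$ for almost all $p$.
\end{enumerate}
\end{main-theorem}

Separability cannot be dropped. Every countable graph is interpretable in $(\Omega,F)$ for some complete algebraically closed $F$ (Proposition~\ref{prop:wild}).

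The proof rests on a general elimination theorem. Following \cite{CS}, a formula of a pair $(M,K)$ is \emph{bounded} if it is built from formulas of $M$ using only connectives and quantifiers over $K$. A \emph{b-space} is a complete metric space with a countable basis of open sets that is described by bounded formulas (Definition~\ref{def:space}).

\begin{theoremA}[Theorem~\ref{thm:general}, with Lemmas~\ref{lem:ultra} and~\ref{lem:real}]
Let $M$ be NIP, and let $K$ be a countable subset whose induced structure has finite dp-rank. Then bounded formulas are closed under quantification over the points of an ultrametric b-space. They are also closed under quantification over $\R$, when $\R$ is presented as the completion of an ordered group interpreted in $K$.
\end{theoremA}

The idea is as follows. A condition on a point agrees with a definable open condition outside a countable definable family of nowhere dense closed sets. By Baire's theorem, it remains only to decide the condition on each of those sets, and we repeat the argument there. The key fact is that \emph{the dp-rank bounds the number of repetitions}. Indeed, the distances from a point to the members of a chain of nowhere dense sets can be varied independently.

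Defining generic truth by induction on formulas is a classical device, familiar from forcing and from Vaught's transforms \cite{Vaught}. Dolich and Goodrick \cite{DG} and Walsberg \cite{Wal} use related finiteness conditions to control the topology of definable sets in ordered groups and in their completions. We also rely on Shelah's expansion theorem \cite{Sh} and on the work of Chernikov and Simon \cite{CS}.

\begin{theoremB}[Theorem~\ref{thm:acvf} and Corollary~\ref{cor:acvf}]
Let $K$ be a countable real-valued field of finite dp-rank, and let $L\supseteq K$ be of Huber or Berkovich type. Then every formula of $(L,K)$ is effectively equivalent to a bounded formula. The pair is NIP, and it is decidable if and only if the valued field $K$ is.
\end{theoremB}

The field $K$ need not be algebraically closed, and the characteristics are arbitrary. For $K=\Q^{\alg}$ with a $p$-adic absolute value, Theorem~B says that quantifiers over $\Omega$ and over $\C_p$ can be replaced by quantifiers over the algebraic numbers. In the Huber case, $L$ realizes \emph{all} types over $K$, as in Poizat's belles paires of stable structures \cite{Poizat}.

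\begin{theoremC}[Theorem~\ref{thm:rcvf}]
Let $K$ be a countable non-trivially valued real closed subfield of $\R(\!(t^\R)\!)$. Then every formula of the pair $(\R(\!(t^\R)\!),K)$ is equivalent to a bounded formula. The pair is decidable and NIP, and its theory does not depend on $K$.
\end{theoremC}

\subsection*{Structure of the paper}
Section~\ref{sec:general} proves Theorem~A and uses no valuation theory. Sections~\ref{sec:acvf} and~\ref{sec:rcvf} prove Theorems~B and~C. In Section~\ref{sec:spaces} we pass to analytic spaces and deduce the Main Theorem. Section~\ref{sec:final} shows that the hypotheses are needed and lists some questions.

\section{General theory of quantifiers over complete spaces}\label{sec:general}

\subsection{Preliminaries and notation}

Throughout this section, $M$ is an NIP $\cL$-structure, possibly many-sorted, and $K$ is a countable subset of one of its sorts. Let $K_\ind$ be the structure on $K$ that names the traces of all $\emptyset$-definable sets of $M$. We assume that $K_\ind$ has dp-rank at most $r<\infty$. A subset of $K^n$ is \emph{externally definable} if it is the trace of a set definable with parameters in an elementary extension of $K_\ind$. We write $[m]=\{1,\dots,m\}$.

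An \emph{ict-pattern} of depth $m$ and width $h$ in the variables $x$ consists of formulas $\theta_k(x,y_k)$ and tuples $e_{k,u}$, for $k\in[m]$ and $u\in[h]$, with the following property. For every $\eta\in[h]^m$, some $x$ satisfies $\theta_k(x,e_{k,u})$ exactly when $u=\eta(k)$.

\begin{fact}\label{fact:nip}\leavevmode
\begin{enumerate}[(1)]
\item The trace on $K^n$ of a set definable in $M$ with parameters is externally definable \cite[Corollary~1.3]{CS}.
\item Projections of externally definable sets are externally definable \cite{Sh}, \cite[Corollary~1.10]{CS}.
\item If $x$ has length $n$, and fixed formulas form ict-patterns in $x$ of depth $m$ and of every width in an elementary extension of $K_\ind$, then $m\leq nr$. This is subadditivity of the dp-rank \cite{KOU}.
\item If every formula of the pair $(M,K)$ is equivalent to a bounded formula, then the pair is NIP \cite[Corollary~2.5]{CS}.
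\end{enumerate}
\end{fact}

We allow formulas to contain \emph{extra predicates}. These apply only to variables ranging over $K$, and they are always interpreted by externally definable sets.

\begin{definition}
A formula is \emph{bounded} if it is built from $\cL$-formulas and extra predicates using connectives and quantifiers over $K$. A relation, or a family of sets, is \emph{b-definable} if one bounded formula defines it for all values of its parameters and all interpretations of the extra predicates.
\end{definition}

By Fact~\ref{fact:nip}(1) and (2), a bounded formula with parameters in $M$ defines an externally definable subset of $K^n$.

\begin{definition}
A b-definable family of sets $I_w\subseteq K^n\times M^l$ is \emph{small} if there are an integer $\mu$ and an $\cL$-formula $\delta(c,z,w)$ such that $\delta$ holds for all $(c,z)\in I_w$ and has at most $\mu$ solutions $z$ for each $(c,w)$.
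\end{definition}

Small sets are countable, and $K^n$ is small. If $Q$ is small and $(Q'_u)_{u\in Q}$ is a small family, then $\{(u,u'):u\in Q,\ u'\in Q'_u\}$ is small. We usually omit the parameters $w$.

\begin{lemma}\label{lem:small}
Quantification over a small set preserves b-definability.
\end{lemma}

\begin{proof}
It suffices to treat $\exists z\,(\delta\wedge\psi)$, with $\delta$ as above and $\psi$ bounded and in prenex form. We use induction on the number of blocks of quantifiers over $K$.

If there is none, use a disjunctive normal form and note that the extra predicates do not involve $z$. An existential block commutes with $\exists z$. For a universal block, since $\delta$ has at most $\mu$ solutions,
\[
\exists z\,\bigl(\delta\wedge\forall e\,\chi(z,e)\bigr)\iff
\forall e_1\dots\forall e_\mu\,\exists z\,\Bigl(\delta\wedge\bigwedge_{j\leq\mu}\chi(z,e_j)\Bigr).
\]
The conjunction has a prenex form with as many blocks as $\chi$.
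\end{proof}

\subsection{Definably presented spaces}

\begin{definition}\label{def:space}
A \emph{b-space} consists of the following data, for each parameter in some b-definable set: a complete metric space $Y$, a small set $I\subseteq K^n\times M^l$, and for each $i\in I$ a non-empty open set $U_i\subseteq Y$ and a real number $\sigma(i)>0$. We call $i$, or $U_i$, a \emph{cell} of \emph{size} $\sigma(i)$. We require:
\begin{enumerate}[(S1)]
\item $\diam U_i\leq\sigma(i)$, and every point of $Y$ lies in cells of arbitrarily small size;
\item the relations $U_i\subseteq U_j$ and $\sigma(i)<\sigma(j)$ are b-definable.
\end{enumerate}
For $J\subseteq I$, put $U_J=\bigcup_{j\in J}U_j$. For a closed set $Z\subseteq Y$, let $T(Z)$ be the set of cells that meet $Z$. A family of closed sets $Z$ is \emph{b-definable} if the family of sets $T(Z)$ is. The b-space is \emph{prunable} if
\begin{enumerate}[(S3)]
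\item[(S3)] for every b-definable family of sets $J\subseteq I$, the family of closed sets $Y\setminus U_J$ is b-definable.
\end{enumerate}
\end{definition}

By (S1), the cells form a basis of the topology. Neither the metric nor the real numbers $\sigma(i)$ are required to be definable. We fix a b-space and keep the notation $n$ for the number of $K$-coordinates of $I$.

The next lemma is where the dp-rank enters.

\begin{lemma}\label{lem:pattern}
Fix the parameters. Let $C_1,\dots,C_m\subseteq I$ be defined by bounded formulas with parameters, and let $H_0,\dots,H_m\subseteq I$ be arbitrary sets with $H_m\neq\emptyset$. Suppose that for all $k\in[m]$, $i\in H_k$ and $\varepsilon>0$ there are $i'\in H_{k-1}$ and $\varepsilon'>0$ such that:
\begin{itemize}
\item $U_{i'}\subseteq U_i$;
\item every cell inside $U_{i'}$ is contained in a cell from $C_k$ of size $<\varepsilon$, but in no cell from $C_k$ of size $<\varepsilon'$.
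\end{itemize}
Then $m\leq nr$.
\end{lemma}

\begin{proof}
Let $\pi\colon I\to K^n$ be the projection, whose fibers have at most $\mu$ elements. For $e\in\pi(I)$, let $s(e)$ be the least size of a cell over $e$. The function $s$ takes arbitrarily small values.

For $e,e'\in\pi(I)$, let $A_k(e,e')$ be the set of cells that are contained in a cell from $C_k$ of size $<s(e)$, but in none of size $<s(e')$. By (S2) and Lemma~\ref{lem:small}, the relation $c\in\pi(A_k(e,e'))$ is given by a bounded formula. So it is the trace of a formula $\theta_k(c;e,e')$ with parameters in an elementary extension of $K_\ind$.

\emph{Step 1.} Fix $q\geq1$. By downward induction on $k$, we choose $e_{k,1},\dots,e_{k,q+1}\in\pi(I)$ with $s(e_{k,t})$ strictly decreasing in $t$, and cells $i_\tau\in H_{k-1}$ for $\tau\in[q]^{\{k,\dots,m\}}$. Writing $A_{k,t}=A_k(e_{k,t},e_{k,t+1})$, we arrange that every cell inside $U_{i_\tau}$ belongs to $A_{j,\tau(j)}$ for all $j\geq k$.

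For the empty $\tau$, take any cell of $H_m$. Suppose that the cells $i_\tau\in H_k$ have been chosen for $\tau\in[q]^{\{k+1,\dots,m\}}$. Choose $e_{k,1}$ arbitrarily. Given $e_{k,t}$, apply the hypothesis to each $i_\tau$ with $\varepsilon=s(e_{k,t})$, and call the resulting cell $i_{(t,\tau)}$. Then choose $e_{k,t+1}$ so that $s(e_{k,t+1})$ is smaller than $s(e_{k,t})$ and than the finitely many resulting numbers $\varepsilon'$.

At the end, for $\tau\in[q]^m$, the tuple $c_\tau=\pi(i_\tau)$ lies in $\pi(A_{k,\tau(k)})$ for every $k$. For fixed $k$, the sets $A_{k,t}$ are pairwise disjoint. Hence $c_\tau\in\pi(A_{k,t})$ for at most $\mu$ values of $t$.

\emph{Step 2.} Given $h\geq1$, take $q>\mu mh^{m+1}$. Choose $t_{k,u}\in[q]$ independently and uniformly at random, for $k\in[m]$ and $u\in[h]$. For $\eta\in[h]^m$, put $\tau_\eta=(t_{k,\eta(k)})_{k}$.

If $u\neq\eta(k)$, then $t_{k,u}$ is independent of $\tau_\eta$. So the event $c_{\tau_\eta}\in\pi(A_{k,t_{k,u}})$ has probability at most $\mu/q$. There are at most $mh^{m+1}$ such events, and therefore some choice avoids all of them. For this choice, the formulas $\theta_k$ form an ict-pattern of depth $m$ and width $h$. Fact~\ref{fact:nip}(3) gives $m\leq nr$.
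\end{proof}

\begin{lemma}\label{lem:height}
Fix the parameters. Let $Z_0\supseteq\dots\supseteq Z_m\neq\emptyset$ be closed subsets of $Y$ such that each $T(Z_k)$ is defined by a bounded formula with parameters. If $Z_k$ is nowhere dense in $Z_{k-1}$ for all $k\in[m]$, then $m\leq nr$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:pattern} with $C_k=H_k=T(Z_k)$. Let $i\in H_k$ and $\varepsilon>0$. Choose a cell $j$ of size $<\varepsilon$ that lies inside $U_i$ and meets $Z_k$. Since $Z_k$ is nowhere dense in $Z_{k-1}$, there is a point $y\in(U_j\cap Z_{k-1})\setminus Z_k$.

Put $\varepsilon'=\frac12\dist(y,Z_k)$, and let $i'$ be a cell of size $<\varepsilon'$ with $y\in U_{i'}\subseteq U_j$. Then $i'\in H_{k-1}$. Every cell inside $U_{i'}$ is contained in $U_j$, and no cell of size $<\varepsilon'$ meets both $U_{i'}$ and $Z_k$.
\end{proof}

We need two kinds of prunable spaces. Call a b-space \emph{ultrametric} if its cells are closed, and $U_i\subseteq U_j$ whenever $U_i\cap U_j\neq\emptyset$ and $\sigma(i)\leq\sigma(j)$.

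\begin{lemma}\label{lem:ultra}
Every ultrametric b-space is prunable.
\end{lemma}

\begin{proof}
Let $Z=Y\setminus U_J$. Let $T_0$ be the set of cells contained in no cell from $J$. Let $T_{k+1}$ be the set of $i\in T_k$ such that $U_i$ contains cells from $T_k$ of arbitrarily small size. Each $T_k$ is b-definable, and $T(Z)\subseteq T_k$ by induction.

Suppose that $T_m=T_{m+1}$. Every $i\in T_m$ then begins a nested sequence of cells from $T_m$ whose sizes tend to $0$. By completeness these cells have a common point $y$. If $y\in U_j$ with $j\in J$, then one of them is contained in $U_j$, contrary to the definition of $T_0$. So $y\in Z$, and $T_m=T(Z)$.

It remains to show that $T_m=T_{m+1}$ for $m=nr+1$. Suppose not. We check the hypothesis of Lemma~\ref{lem:pattern} with $H_k=T_k\setminus T_{k+1}$ and $C_k=T_{k-1}$, which gives a contradiction.

Let $i\in H_k$ with $k\geq1$, and let $\varepsilon>0$. The cell $U_i$ contains arbitrarily small cells from $T_{k-1}$, but not from $T_k$. So it contains a cell $i'\in H_{k-1}$ of size $<\varepsilon$. Since $i'\notin T_k$, there is $\varepsilon'\in(0,\sigma(i')]$ such that $U_{i'}$ contains no cell from $T_{k-1}$ of size $<\varepsilon'$. By the ultrametric condition, no such cell meets $U_{i'}$. Thus $i'$ and $\varepsilon'$ are as required.
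\end{proof}

\begin{lemma}\label{lem:real}
Let $K_0\subseteq K$ be b-definable, and let $g$ map $K_0$ onto a dense subgroup $\Lambda$ of $(\R,+)$. Suppose that the relation $g(c_1)+g(c_2)<g(c_3)+g(c_4)$ is b-definable. Take as cells the non-empty intervals $(g(c),g(c'))$, with their lengths as sizes. Then $\R$ is a prunable b-space.
\end{lemma}

\begin{proof}
Conditions (S1) and (S2) are clear. A cell meets $\R\setminus U_J$ if and only if it contains a closed interval $[a,b]$, with $a<b$ in $\Lambda$, that is not covered by $U_J$. By Lebesgue's number lemma and the density of $\Lambda$, the interval $[a,b]$ is covered if and only if
\[
\exists\varepsilon\in\Lambda_{>0}\ \ \forall z\in\Lambda\cap[a,b]\ \ \exists j\in J\quad(z-\varepsilon,z+\varepsilon)\subseteq U_j .
\]
This condition is b-definable.
\end{proof}

\subsection{The elimination theorem}

Let $\xi$ be a variable for a point of $Y$. A \emph{$Y$-formula} is built from bounded formulas and the formulas $\xi\in U_i$, where $i$ is a variable for a cell, using connectives and quantifiers over small sets.

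\begin{lemma}\label{lem:generic}
Suppose that $Y$ is prunable. Let $\psi(\xi)$ be a $Y$-formula and let $Z$ be a b-definable family of closed sets. Then there are a b-definable family of sets $W\subseteq I$, and finitely many b-definable families $(N_u)_{u\in Q}$ of closed nowhere dense subsets of $Z$, each indexed by a small set $Q$, such that
\[
\psi(\xi)\iff\xi\in U_W\qquad\text{for all $\xi\in Z$ lying in no $N_u$.}
\]
\end{lemma}

\begin{proof}
We use induction on $\psi$. For a bounded formula, let $W$ be $I$ or $\emptyset$ according to its truth value. For $\xi\in U_i$, let $W=\{i\}$. For a disjunction, or an existential quantifier over a small set, take the union of the sets $W$ and collect all the exceptional sets $N_u$. Lemma~\ref{lem:small} preserves b-definability.

Suppose that $W$ works for $\psi$. Let $W'$ be the set of cells $i$ with $U_i\cap U_W\cap Z=\emptyset$. This says that no cell from $T(Z)$ is contained both in $U_i$ and in a cell from $W$, so $W'$ is b-definable. Put $N=Z\setminus(U_W\cup U_{W'})$.

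Every cell either belongs to $W'$ or meets $U_W\cap Z$, so the closed set $N$ is nowhere dense in $Z$. Moreover $N=Y\setminus U_J$ for $J=(I\setminus T(Z))\cup W\cup W'$, so $N$ is b-definable by (S3). The sets $U_W$ and $U_{W'}$ are complementary on $Z\setminus N$. Hence $W'$ works for $\neg\psi$, once $N$ is added to the exceptional sets.
\end{proof}

\begin{theorem}\label{thm:general}
Let $Y$ be a prunable b-space and let $\psi(\xi,w)$ be a $Y$-formula. Then the relation $\exists\xi\in Y\,\psi(\xi,w)$ is b-definable.
\end{theorem}

\begin{proof}
For every b-definable family $Z$ of closed sets we define bounded formulas $\chi_{Z,m}$, by induction on $m$. Let $\chi_{Z,0}$ be false. With $W$ and $N_u$ given by Lemma~\ref{lem:generic} for $\psi$ and $Z$, let $\chi_{Z,m+1}$ say that
\[
W\cap T(Z)\neq\emptyset\quad\text{or}\quad\chi_{N_u,m}\text{ holds for some exceptional set }N_u.
\]

We claim that $\chi_{Z,m}$ implies that some point of $Z$ satisfies $\psi$. If $W\cap T(Z)\neq\emptyset$, then $U_W\cap Z$ is a non-empty open subset of the complete metric space $Z$. There are only countably many sets $N_u$, so by Baire's theorem they do not cover it. Any remaining point satisfies $\psi$. In the other case the claim follows by induction.

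Conversely, suppose that $\xi\in Z$ satisfies $\psi$ and that $\chi_{Z,m+1}$ fails. Then $\xi\notin U_W$, so $\xi$ lies in some $N_u$, and $\chi_{N_u,m}$ fails. Iterating, we obtain a chain $Z=Z_0\supseteq\dots\supseteq Z_{m+1}\ni\xi$ as in Lemma~\ref{lem:height}. This is impossible for $m=nr$. Therefore $\chi_{Y,nr+1}$ is the required formula.
\end{proof}

\begin{remark}\label{rem:effective}
For the spaces of Lemmas~\ref{lem:ultra} and~\ref{lem:real}, the bounded formula is constructed explicitly from $\psi$, from $r$, and from the formulas and bounds that present the space and the small sets. It does not depend on $(M,K)$ in any other way.
\end{remark}

\section{Pairs of valued fields}\label{sec:acvf}

\subsection{The setting}

We write valuations multiplicatively, and $B(a,s)$ denotes the closed ball $\{x:|x-a|\leq s\}$. The language $\cL$ has a field sort and a value sort, which includes $0$. The theory $\ACVF$ is NIP and eliminates quantifiers in two sorts \cite{HHM}. Thus every formula is effectively equivalent to a boolean combination of inequalities $t\leq t'$, where $t$ and $t'$ are products of value variables and terms $|f(x)|$, with $f$ a polynomial over $\Z$.

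Let $K$ be a countable real-valued field of dp-rank at most $r$ as a valued field, and put $G=|K^\times|$. For example, one may take $r=1$ if $K$ is algebraically closed or $p$-adically closed \cite{DGL}. Let $L\supseteq K$ be of Huber or Berkovich type. In both cases the residue field of $L$ is uncountable, and every nested sequence of closed balls has a common point.

By quantifier elimination, $K_\ind$ is a definitional expansion of the valued field $K$. So Section~\ref{sec:general} applies with $M=L$.

\begin{theorem}\label{thm:acvf}
Every formula of the pair $(L,K)$, possibly with extra predicates, is equivalent to a bounded formula. The latter can be computed from the formula, from $r$, from the type of $L$, and from whether $G$ is dense or discrete.
\end{theorem}

The predicate for $K$ is itself a bounded formula. It therefore suffices to eliminate one existential quantifier of each sort, which we do in Propositions~\ref{prop:value} and~\ref{prop:field}. Effectivity and uniformity follow from these constructions and Remark~\ref{rem:effective}.

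In both proofs we put the bounded formula $\psi$ in prenex form, with a quantifier-free matrix. We write $c$ for the tuple of its bound variables, which range over $K$.

\subsection{Quantifiers over values}

\begin{proposition}\label{prop:value}
If $\psi(\gamma,w)$ is bounded and $\gamma$ is a value variable, then $\exists\gamma\,\psi(\gamma,w)$ is b-definable.
\end{proposition}

\begin{proof}
The case $\gamma=0$ is a substitution, so let $\gamma$ range over $|L^\times|$. Consider an inequality $\gamma^kt\leq\gamma^{k'}t'$, where $t$ and $t'$ do not involve $\gamma$. If $k=k'$ or $tt'=0$, its truth does not depend on $\gamma$. Otherwise it compares $\gamma$ with $(t'/t)^{1/(k-k')}$.

We may thus assume that $\gamma$ occurs only in formulas $\gamma<e_j(c,w)$ and $\gamma=e_j(c,w)$. Here the $e_j$ are finitely many $\cL$-definable functions, each equal to such a root where the root is defined and non-zero, and to $1$ elsewhere. Let $E$ be the union of $G$ and the set of all values $e_j(c,w)$, as $c$ ranges over $K$. Quantifiers over $E$ can be expressed by quantifiers over $K$.

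For a fixed polynomial $f$, the elements $f(c,w)$ lie in a finite-dimensional $K$-subspace of $L$. Non-zero elements whose values lie in distinct cosets of $G$ are linearly independent over $K$. Hence, for some $k$,
\begin{equation}\label{eq:cosets}
\text{$E$ is contained in finitely many cosets of $G^{1/k}$.}
\end{equation}
We identify the archimedean group $G^{1/k}$ with a subgroup of $\R_{>0}$.

The condition $\exists\gamma\in E\,\psi$ is b-definable. For $\gamma\notin E$, put $A_\gamma=\{e\in E:e<\gamma\}$. Then $\psi(\gamma)$ is equivalent to $\psi^*(A_\gamma)$, where $\psi^*(A)$ is obtained by replacing $\gamma=e_j$ with a false formula and $\gamma<e_j$ with $e_j\notin A$.

Call an initial segment of $E$ \emph{realized} if it equals $A_\gamma$ for some $\gamma\notin E$.
\begin{itemize}
\item If $L$ is of Huber type, every initial segment is realized, by saturation.
\item If $L$ is of Berkovich type and $G$ is discrete, then $E$ is closed and discrete in $\R_{>0}$ by \eqref{eq:cosets}. So $A$ is realized exactly when $\emptyset\neq A\neq E$.
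\item If $L$ is of Berkovich type and $G$ is dense, then $A$ is realized exactly when $\emptyset\neq A\neq E$, the set $A$ has no maximum, and $E\setminus A$ has no minimum.
\end{itemize}
In each case, the statement ``$A$ is realized and $\psi^*(A)$'' is built from bounded formulas and membership in $A$, using connectives and quantifiers over $K$. Call it $\chi(A)$.

It remains to quantify over initial segments. We claim that they are exactly $\emptyset$, the sets $\{x\in E:x\leq e\}$, and the sets
\[
A(e,\lambda)=\{x\in E:x\leq eg\text{ for some }g\in G\text{ with }g<\lambda\},
\]
where $e\in E$ and $\lambda\in(0,\infty]$. Moreover, only $\lambda=\infty$ is needed if $G$ is discrete.

All these sets are initial segments. Conversely, let $A$ be a non-empty initial segment without a maximum. By \eqref{eq:cosets}, there is $e\in A$ such that $A\cap eG^{1/k}$ is cofinal in $A$. The set $H=\{h\in G^{1/k}:eh\in A\}$ has no maximum. Let $\lambda\in(0,\infty]$ be its supremum in the real numbers. If $G$ is discrete, then $\lambda=\infty$. In all cases $H$ and $G\cap(0,\lambda)$ are mutually cofinal, so $A=A(e,\lambda)$.

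Quantification over these segments is clearly b-definable, except over $A(e,\lambda)$ with $\lambda<\infty$ and $G$ dense. For that case, present $Y=\R$ as in Lemma~\ref{lem:real}, using the map $c\mapsto\log|c|$ on $K^\times$. Put $\xi=\log\lambda$. For $g\in G$, we have $g<\lambda$ if and only if $\xi$ lies in a cell with left endpoint at least $\log g$. So $\chi(A(e,\lambda))$ is a $Y$-formula, and Theorem~\ref{thm:general} eliminates the quantifier over $\lambda$.
\end{proof}

\subsection{Quantifiers over the field}

\begin{proposition}\label{prop:field}
If $\psi(x,w)$ is bounded and $x$ is a field variable, then $\exists x\,\psi(x,w)$ is b-definable.
\end{proposition}

\begin{proof}
The variable $x$ occurs in finitely many terms $|f_j(x,c,w)|$. Let $D_c$ consist of $0$ and the roots in $L$ of those polynomials $f_j(X,c,w)$ that are not identically zero. Let $D$ be the union of the sets $D_c$, as $c$ ranges over $K$. The set $\{(c,d):d\in D_c\}$ is small, so $D$ is countable and we may quantify over it. Factoring the polynomials gives:
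\begin{itemize}
\item[$(*)$] for fixed $c$ and $w$, the truth of an atomic subformula $\alpha(x,c,w)$ of $\psi$ depends only on the distances $|x-d|$ for $d\in D_c$.
\end{itemize}
We treat separately the elements $b\in L$ that have a nearest point in $D$ and those that do not.

\emph{Step 1: elements with a nearest point.} If $d\in D$ is nearest to $b$ and $\rho=|b-d|$, then
\begin{equation}\label{eq:nearest}
|b-d'|=\max(\rho,|d-d'|)\qquad\text{for all }d'\in D.
\end{equation}
Conversely, for every $d\in D$ and $\rho\in|L|$, some $b$ satisfies \eqref{eq:nearest}. If $\rho=0$, take $b=d$. Otherwise $B(d,\rho)$ is the disjoint union of uncountably many open balls of radius $\rho$, and we take $b$ in one that misses $D$.

Let $\psi_1(d,\rho,w)$ be obtained from $\psi$ by replacing each atomic subformula $\alpha$ that involves $x$ with the $\cL$-formula
\[
\exists x\,\Bigl(\alpha(x,c,w)\wedge\forall d'\in D_c\ \ |x-d'|=\max(\rho,|d-d'|)\Bigr).
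\]
By $(*)$, some element with a nearest point in $D$ satisfies $\psi$ if and only if $\exists\rho\,\exists d\in D\,\psi_1(d,\rho,w)$. This is b-definable by Lemma~\ref{lem:small} and Proposition~\ref{prop:value}.

\emph{Step 2: the spaces $Y_\rho$.} For $\rho\in|L|$, let $S_\rho$ be the set of distances $|d-d'|>\rho$ with $d,d'\in D$. Call $\rho$ \emph{admissible} if $S_\rho$ is non-empty and has no minimum. This condition is b-definable. For admissible $\rho$, choose a strictly increasing map $\sigma\colon S_\rho\to\R_{>0}$ with infimum $0$. Such a map exists because $S_\rho$ is countable.

Let $X_\rho$ be the set of $b\in L$ such that $B(b,s)$ meets $D$ for every $s\in S_\rho$. Let $Y_\rho$ be the quotient of $X_\rho$ that identifies $b$ and $b'$ when $|b-b'|\leq s$ for all $s\in S_\rho$. It carries the ultrametric
\[
\dist(b,b')=\inf\{\sigma(s):s\in S_\rho,\ |b-b'|\leq s\}.
\]
The set on the right is non-empty: if $d,d'\in D$ lie within $s\in S_\rho$ of $b,b'$ respectively, then $|b-b'|\leq\max(s,|d-d'|)\in S_\rho$.

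The space $Y_\rho$ is complete. Indeed, take a decreasing coinitial sequence $(s_k)$ in $S_\rho$. For each $k$, a Cauchy sequence eventually lies in a single ball $B(d_k,s_k)$ with $d_k\in D$. These balls are nested, and any common point lies in $X_\rho$ and represents the limit.

For $d\in D$ and $s\in S_\rho$, let the cell $U_{d,s}$ be the image of $X_\rho\cap B(d,s)$, with size $\sigma(s)$. The cells are indexed by triples from $D$, hence by a small set. They are non-empty and satisfy (S1). They are open and closed, since two points at distance $<\sigma(s)$ lie in the same closed ball of radius $s$. Two cells that meet are nested according to their sizes.

The image of $D$ is dense in $Y_\rho$. So one cell is contained in another if and only if this holds for their points in $D$, which gives (S2). Thus $Y_\rho$ is an ultrametric b-space, and it is prunable by Lemma~\ref{lem:ultra}.

\emph{Step 3: elements without a nearest point.} Call $\xi\in Y_\rho$ a \emph{hole} if it is not in the image of $D$. Equivalently, for every $d\in D$, some cell contains $\xi$ but not $d$. This is a $Y_\rho$-formula.

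Suppose that $b$ represents a hole. For every $d\in D$ there is $s\in S_\rho$ with $s<|b-d|$, and $B(b,s)$ meets $D$. So $b$ has no nearest point in $D$.

Conversely, suppose that $\Delta=\{|b-d|:d\in D\}$ has no minimum. Every element of $\Delta$ is a distance between points of $D$, since $|b-d'|<|b-d|$ implies $|d-d'|=|b-d|$. Choose $\rho$ below all of $\Delta$ and at least as large as every distance between points of $D$ that lies below all of $\Delta$. In the Huber case such a $\rho$ exists by saturation, and in the Berkovich case we take $\rho=\inf\Delta$. Then $S_\rho$ and $\Delta$ are mutually coinitial. So $\rho$ is admissible, and $b$ represents a hole of $Y_\rho$.

Let $b$ represent a hole $\xi$. For each atomic subformula $\alpha$, we claim that $\alpha(b,c,w)$ is equivalent to the $Y_\rho$-formula
\begin{equation}\label{eq:hole}
\text{there is a cell $U_{d,s}\ni\xi$ such that $\alpha(x,c,w)$ holds for all $x\in B(d,s)$.}
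\end{equation}
Clearly \eqref{eq:hole} implies $\alpha(b,c,w)$. For the converse, choose $s\in S_\rho$ smaller than the finitely many distances from $b$ to $D_c$. By $(*)$, the truth value of $\alpha$ is constant on $B(b,s)$, and this ball equals $B(d,s)$ for some $d\in D$.

Let $\psi_2(\xi,\rho,w)$ be obtained from $\psi$ by making the substitutions \eqref{eq:hole}. Some element without a nearest point in $D$ satisfies $\psi$ if and only if
\[
\exists\rho\,\Bigl(\rho\text{ is admissible}\ \wedge\ \exists\xi\in Y_\rho\,\bigl(\xi\text{ is a hole}\wedge\psi_2(\xi,\rho,w)\bigr)\Bigr).
\]
Theorem~\ref{thm:general} eliminates the quantifier over $\xi$, and Proposition~\ref{prop:value} then eliminates the one over $\rho$.
\end{proof}

This completes the proof of Theorem~\ref{thm:acvf}.

\begin{corollary}\label{cor:acvf}\leavevmode
\begin{enumerate}[(1)]
\item The pair $(L,K)$ is NIP.
\item Every sentence of the pair is effectively equivalent to a sentence of the valued field $K$, with the same uniformity as in Theorem~\ref{thm:acvf}. In particular, the pair is decidable if and only if $K$ is.
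\item The subsets of $K^n$ definable in the pair without parameters are definable in $K$. Those definable with parameters are externally definable.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is Fact~\ref{fact:nip}(4). By quantifier elimination in $L$, a bounded formula without extra predicates whose free variables range over $K$ is equivalent to a formula of $K$. This gives (2) and the first half of (3). The second half follows from Fact~\ref{fact:nip}(1) and (2).
\end{proof}

\section{Pairs of real closed valued fields}\label{sec:rcvf}

\subsection{The Hahn field over a countable subfield}

In this section $L=\R(\!(t^\R)\!)$, with $|t^a|=2^{-a}$, and $\cL$ also contains the ordering of the field. The theory $\RCVF$ is complete and decidable. It eliminates quantifiers \cite{Mellor}, so formulas are as in Section~\ref{sec:acvf}, with sign conditions on polynomials added. It is weakly o-minimal \cite{Dick}, hence dp-minimal \cite{DGL}.

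\begin{theorem}\label{thm:rcvf}
Let $K$ be a countable non-trivially valued real closed subfield of $L$. Then every formula of $(L,K)$ is effectively equivalent to a bounded formula, which does not depend on $K$. The pair is decidable and NIP, and its theory does not depend on $K$.
\end{theorem}

\begin{proof}
The proof of Proposition~\ref{prop:value} for the Berkovich type, with $G$ dense, applies without change. We adapt Proposition~\ref{prop:field}.

Let $D_c$ consist of $0$ and the real parts of the roots in $L(\sqrt{-1})$ of the non-zero polynomials $f_j(X,c,w)$. These now include the polynomials in sign conditions. Each of them is a product of linear factors and factors $(X-u)^2+v^2$ with $v\neq0$. The latter are positive, with absolute value $\max(|x-u|,|v|)^2$ at $x$. So an atomic formula $\alpha(x,c,w)$ depends only on the signs and the absolute values of $x-d$ for $d\in D_c$.

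Steps 2 and 3 go through unchanged, since $L$ is spherically complete and its balls are convex. For Step 1, let $d\in D$ be nearest to $b$, and put $\rho=|b-d|$. If $\rho=0$, then $b=d$, and we quantify over $D$. Suppose that $\rho>0$.

\emph{Case 1: no point of $D$ is at distance exactly $\rho$ from $d$.} For $d'\in D$, the element $b-d'$ has the sign and absolute value of $d-d'$ if $|d-d'|>\rho$, and those of $b-d$ if $|d-d'|<\rho$. So $\alpha(b,c,w)$ is equivalent to the $\cL$-formula saying that $\alpha$ holds at every point at distance $\rho$ from $d$ on the same side of $d$ as $b$. For any such $d$ and $\rho$, both sides occur. We conclude by Lemma~\ref{lem:small} and Proposition~\ref{prop:value}.

\emph{Case 2: $e=d'-d$ has absolute value $\rho$ for some $d'\in D$.} The residue field of $K$ is a subfield of $\R$. So Lemma~\ref{lem:real} applies to the residue map on the valuation ring of $K$, and it presents $Y=\R$ as a prunable b-space.

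Call $\xi\in\R$ \emph{free} if it is not the residue of $(d''-d)/e$ for any $d''\in D\cap B(d,|e|)$. This is a $Y$-formula. It says that for each $d''\in D$ there is a cell $(\res a,\res a')\ni\xi$ with $(d''-d)/e\notin[a,a']$.

Since $d$ is nearest to $b$, the residue $\xi$ of $(b-d)/e$ is free. Conversely, for any distinct $d,d'\in D$, every free $\xi$ arises in this way from $b=d+\xi e$. For such $b$ and $\xi$, the formula $\alpha(b,c,w)$ is equivalent to the following $Y$-formula: there is a cell $(\res a,\res a')\ni\xi$ such that $\alpha(d+ze,c,w)$ holds for all $z\in L$ with $a\leq z\leq a'$.

Indeed, $(b-d)/e$ lies in $[a,a']$ for every cell containing $\xi$. Moreover, we can choose the cell so that its closure avoids the finitely many residues coming from $D_c$. The signs and absolute values of $d+ze-d''$, for $d''\in D_c$, are then constant on $[a,a']$. Theorem~\ref{thm:general} eliminates the quantifier over $\xi$, and Lemma~\ref{lem:small} eliminates those over $d$ and $d'$.

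The last assertions follow as in Corollary~\ref{cor:acvf}.
\end{proof}

\begin{remark}
By \cite[Sections~6.3 and~7.4]{CHY}, all types over $L$ are definable, and for each formula $\varphi$ their $\varphi$-parts form a definable family. Every type over $K$ extends to $L$. Hence the space of $\varphi$-parts of all types over $K$ is interpretable in $(L,K)$. Any finite collection of these spaces, taken together with $K$, is therefore decidable and NIP. This covers each finite level of the real spectrum of a variety over $K$.
\end{remark}

\section{Berkovich and Huber spaces}\label{sec:spaces}

\subsection{Quantifiers over analytic points}

\begin{definition}\label{def:adic}
Let $F$ be a real-valued field. An \emph{adic point} of affine $n$-space over $F$ is an equivalence class of valuations $|\cdot|_p$ on $F[x_1,\dots,x_n]$, possibly with non-zero support, that extend the absolute value of $F$ and whose non-zero values each lie between two elements of $|F^\times|$. Write $f\preccurlyeq_pg$ for $|f|_p\leq|g|_p$.

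Let $A_{n,d}(F)$ be the set of restrictions of the preorders $\preccurlyeq_p$ to polynomials of degree at most $d$. The structure $\cA(F)$ consists of the valued field $F$, the sorts $A_{n,d}(F)$, and the relations $f\preccurlyeq_pg$ between a point $p$ and the coefficients of $f$ and $g$.
\end{definition}

For complete $F$, the adic points are the points of Huber's affine space \cite{Huber}. If $|F^\times|$ is dense, the Berkovich point \cite{Berk} attached to $p$ is the seminorm
\[
N_p(f)=\inf\{|c|:c\in F,\ f\preccurlyeq_pc\},
\]
and every Berkovich point arises in this way. The relation $N_p(f)\leq N_{p'}(g)$ is definable in $\cA(F)$. It says that $g\preccurlyeq_{p'}c$ and $|c|<|c'|$ imply $f\preccurlyeq_pc'$, for all $c,c'\in F$. Thus the Berkovich space is interpretable in $\cA(F)$ level by level.

Let $K$ be as in Section~\ref{sec:acvf}, with completion $\widehat K$, and let $L\supseteq K$ be of Huber type. Call $a\in L$ \emph{finite} if $|a|\leq|c|$ for some $c\in K$, and \emph{infinitesimal} if $|a|<|c|$ for all $c\in K^\times$. The finite elements form a valuation ring whose maximal ideal consists of the infinitesimals. Let $L_0$ be its residue field, with the valuation induced by that of $L$. The value group of $L_0$ is the convex hull of $G$.

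By saturation, the closure of $K$ in $L_0$ is a copy of $\widehat K$. Both $L_0$ and $\widehat K$ are interpretable in $(L,K)$.

\begin{lemma}\label{lem:points}
The adic points over $K$, and likewise those over $\widehat K$, are exactly the valuations $f\mapsto|f(a)|$ with $a\in L_0^n$.
\end{lemma}

\begin{proof}
Each such valuation is an adic point. Conversely, an adic point over $K$ is induced by a tuple in some algebraically closed valued extension of $K$. By quantifier elimination and saturation, it is induced by a tuple of $L$. This tuple is finite, and no polynomial over $K$ takes a non-zero infinitesimal value on it. So its image in $L_0^n$ induces the same point.

It remains to see that an adic point $p$ over $\widehat K$ is determined by its restriction to $K[x]$. Approximate $f\in\widehat K[x]$ coefficientwise by polynomials $f_k\in K[x]$ of bounded degree. Then $|f|_p=0$ if and only if $|f_k|_p$ eventually drops below every element of $G$. Otherwise $|f|_p=|f_k|_p$ for all large $k$.
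\end{proof}

\begin{theorem}\label{thm:spaces}
Let $K$ be a countable real-valued field of finite dp-rank.
\begin{enumerate}[(1)]
\item In $\cA(K)$, every formula is effectively equivalent to one without quantifiers over points.
\item The structure $\cA(\widehat K)$ is NIP, and it is decidable if $K$ is. The same holds for $(\Omega,\widehat K)$, for every $\Omega\supseteq\widehat K$ of Berkovich type.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Equality of points can be expressed by quantifying over polynomials. Using Lemma~\ref{lem:points}, replace each bound point variable by a finite tuple $a$ of $L$. The relation $f\preccurlyeq g$ then becomes ``$f(a)$ is infinitesimal or $|f(a)|\leq|g(a)|$''. The same description shows that each relation $\preccurlyeq_p$ is externally definable. So the free point variables may be treated as extra predicates. Theorem~\ref{thm:acvf} and quantifier elimination in $L$ now give a formula of the valued field $K$ in these predicates.

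(2) By Lemma~\ref{lem:points}, $\cA(\widehat K)$ is interpretable in $(L,K)$, by a computable interpretation that does not depend on $K$. In $(\Omega,K)$, the field $\widehat K$ is the closure of $K$. It is defined by
\[
\forall c\in K^\times\ \exists c'\in K\quad|x-c'|<|c|.
\]
Corollary~\ref{cor:acvf} applies to both pairs.
\end{proof}

For instance, part (2) applies to $\widehat K=\Q_p$, with $K=\Q_p\cap\Q^{\alg}$.

\begin{proof}[Proof of the Main Theorem]
Choose a countable dense algebraically closed subfield $K$ of $F$. Then $F=\widehat K$, the field $K$ is dp-minimal, and $G$ is dense. By Corollary~\ref{cor:acvf}(2) and the interpretations above, a sentence about $\cA(F)$ or $(\Omega,F)$ is effectively equivalent to a sentence about the valued field $K$. The latter sentence does not depend on $F$.

The completions of $\ACVF$ are decidable, and they are determined by the characteristic and the residue characteristic. Together with Theorem~\ref{thm:spaces}(2), this gives (1) and (2). Part (3) follows from the compactness theorem applied to $\ACVF$.
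\end{proof}

\section{Concluding remarks and open questions}\label{sec:final}

\subsection{The hypotheses are needed}

Finite dp-rank cannot simply be omitted from Theorem~B. Let $K=\Q$ with a $p$-adic absolute value, and let $L$ be of Berkovich type. The pair defines $\Z$ by \cite{JR}, and it defines $\Q_p$. Through $p$-adic digits it therefore interprets second-order arithmetic. Bounded formulas without parameters, on the other hand, define only arithmetical subsets of $\Z$.

Separability cannot be omitted from the Main Theorem. In the spirit of Delon's undecidability theorem \cite{Delon2}, the next example stores information in the radii of the points of type 4.

\begin{proposition}\label{prop:wild}
For every countable graph there is a complete algebraically closed real-valued field $F$ such that the graph is interpretable without parameters in $(\Omega,F)$, for every $\Omega\supseteq F$ of Berkovich type. In particular, such a pair can be undecidable and can have the independence property.
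\end{proposition}

\begin{proof}
Let $H=\Q^{\alg}(\!(t^\Q)\!)$, with $|t|=1/2$ and value group $G=2^\Q$. This field is algebraically closed and spherically complete. Let $F_0\subseteq H$ be the algebraically closed subfield of Puiseux series.

For each real $\rho>0$, choose rationals $q_1<q_2<\cdots$ with $2^{-q_k}\to\rho$, and put $b_\rho=\sum_kt^{q_k}$. The distance from $b_\rho$ to $F_0$ is $\rho$. The ball $B(b_\rho,\rho)$ misses $F_0$, since the support of each of its elements contains all the $q_k$.

Let $S\subseteq\R_{>0}$ be any union of cosets of $G$. By Zorn's lemma, choose an algebraically closed field $F$ with $F_0\subseteq F\subseteq H$ that is maximal subject to missing $B(b_\rho,\rho)$ for all $\rho\notin S$. For $b\in H\setminus F$, let $\delta(b)$ be the distance from $b$ to $F$. It is not attained, because $H/F$ is immediate. We claim that the set of values of $\delta$ is $\R_{>0}\setminus S$.

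Certainly $\delta(b_\rho)=\rho$ for $\rho\notin S$. Conversely, let $b\in H\setminus F$. By maximality, $F(b)^{\alg}$ meets $B(b_\rho,\rho)$ for some $\rho\notin S$. The field $F(b)$ has divisible value group and algebraically closed residue field of characteristic $0$, so it is dense in its algebraic closure. Hence this ball contains $f(b)$ for some non-constant $f\in F(X)$, and $\delta(f(b))=\rho$.

Choose $c\in F$ so close to $b$ that $B=B(c,s)$, with $s=|b-c|$, contains no pole of $f$ and no zero of $f'$. On $B$, write $f=\sum_i a_i(X-c)^i$. Since $f'$ has no zero on $B$ and the residue characteristic is $0$, we have $|a_i|s^i<|a_1|s$ for $i\geq2$. So $f$ maps $B$ onto a ball and multiplies distances by $|a_1|\in G$. It maps $F\cap B$ onto $F\cap f(B)$, as $F$ is algebraically closed. Thus $\rho=|a_1|\delta(b)$. Therefore $\delta(b)$ is positive and lies outside $S$, which proves the claim. In particular, $F$ is closed in $H$, hence complete.

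Both $H$ and $\Omega$ are spherically complete. So the non-attained distances to $F$ are the same in the two fields, and $S$ is definable without parameters in $(\Omega,F)$.

Given a countable graph, choose positive reals $a_v$, one for each vertex $v$, that are multiplicatively independent modulo $G$. Let $S$ be the union of the cosets of all $a_v$, all $a_v^2$, and all $a_ua_v$ with $u$ and $v$ adjacent. The cosets $a_vG$ are exactly the cosets $xG$ with $x\in S$ and $x^2\in S$. Two distinct vertices are adjacent exactly when the product of their cosets lies in $S$. This interprets the graph.
\end{proof}

\subsection{Some open questions}

For a complete field, our proof reduces all quantifiers to a countable dense subfield, because Baire's theorem is applied to families indexed by $K$.

\begin{question}
Is every formula of $(\Omega,\C_p)$ equivalent to one whose quantifiers range over $\C_p$ itself? Does the Main Theorem hold for the completed algebraic closure of $\C(\!(t)\!)$, which is not separable?
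\end{question}

\begin{question}
Does Theorem~B hold when $K$ is only assumed to be NIP?
\end{question}

\begin{question}
Does Theorem~B extend to valued fields with analytic structure? Section~\ref{sec:general} applies to any NIP expansion whose induced structure on $K$ has finite dp-rank, so the problem is to find substitutes for \eqref{eq:cosets} and $(*)$.
\end{question}

\end{document}
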